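\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{cnv}[nul]{Convention}
\newtheorem{ntn}[nul]{Notation}
\newtheorem{exm}[nul]{Example}
\newtheorem{rec}[nul]{Recollection}
\newtheorem{qst}[nul]{Question}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Einf}{\mathbb{E}_\infty}
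\newcommand{\Hinf}{\mathbb{H}_\infty}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\bgl}{\mathrm{bgl}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\rk}{rk}

\title{Hecke relations and orientations of topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Witten genus and the level $N$ elliptic genera have no $\Einf$ analogues for the topological automorphic forms of Behrens and Lawson. At every height $n\geq 3$, every prime and every level, there is no $\Einf$-ring map to $\TAF$ from $\MU\langle r\rangle$ or $\MO\langle r\rangle$ for any $r$, and no complex orientation of $\TAF$ satisfies the Ando criterion. This remains true on every Zariski neighborhood of a point of height $n$.
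\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The central cohomology theories of heights $1$ and $2$ receive $\Einf$-ring maps from bordism spectra. The $\widehat{A}$-genus, the Witten genus and Hirzebruch's level $N$ elliptic genus are refined by $\Einf$-ring maps
\[\mathrm{MSpin}\to \mathrm{ko},\qquad \mathrm{MString}\to\tmf,\qquad \MU\to\tmf_1(N),\]
due respectively to Joachim \cite{Joa}, Ando--Hopkins--Rezk \cite{AHR} and Senger \cite{Sen}; see also \cite{Abs}.

Every $\Einf$- or $\Hinf$-ring map out of $\MU$ obeys a compatibility with power operations known as the \emph{Ando criterion}. Senger shows that this criterion is also sufficient for even Landweber exact $\Einf$-rings of height at most $2$, and verifies it for the level $N$ genus using the geometry of elliptic curves. He then raises the problem of understanding $\Einf$-complex orientations at heights $\geq 3$.

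For Lubin--Tate theories, structured orientations exist at all heights. Ando \cite{And} and Zhu \cite{Zhu} constructed complex orientations satisfying the Ando criterion (see also \cite{Rez26}), and Burklund--Schlank--Yuan \cite{BSY} constructed $\Einf$-complex orientations over algebraically closed residue fields.

The global counterparts of Lubin--Tate theories are the spectra $\TAF$ of topological automorphic forms \cite{BL}. It has been hoped that they carry an analogue of the Witten genus. This problem is discussed in \cite{Beh}, and it is one of the motivations for the Eisenstein measures of \cite{Eis}. We show that no classical bordism spectrum gives such an $\Einf$-orientation, however much level structure is added, and that the failure is already visible Zariski locally.

\subsection{Topological automorphic forms}

Fix a prime $p$, an integer $n\geq 2$, and a Shimura datum as in \cite{BL}. The datum consists of:
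\begin{itemize}
\item an imaginary quadratic field $F$ in which $p=u\bar u$ splits;
\item a central simple $F$-algebra $B$ of degree $n$, split at $u$ and $\bar u$, with a positive involution of the second kind and a maximal order $\mathcal{O}_B$ preserved by the involution at $p$;
\item a free $B$-module of rank one with a compatible alternating form of signature $(1,n-1)$, and a lattice in it which is self-dual at $p$.
\end{itemize}
Fix also an arbitrary prime-to-$p$ level $K^p$.

\begin{ntn}
Let $X$ be the associated Shimura stack, which is smooth over $\Z_p$ of relative dimension $n-1$. It classifies abelian schemes $A$ of dimension $n^2$ with an $\mathcal{O}_B$-action, a prime-to-$p$ polarization $\lambda$ and a level structure. The group $A[u^\infty]$ is a sum of $n$ copies of a $p$-divisible group $\G$ of dimension $1$ and height $n$. We write $\omega$ for the corresponding rank one summand of the Hodge bundle, $\Xh$ for the $p$-completion of $X$, and $X_0$ for the special fiber. The \emph{height} of a point of $X_0$ is the height of the formal group of $\G$ there. Points of height $1$ are \emph{ordinary}.
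\end{ntn}

By a theorem of Lurie \cite[Theorem 8.1.4]{BL}, $\Xh$ carries an \'etale sheaf of $\Einf$-rings $\Otop$. For affine $U$, the ring $\Otop(U)$ is even and Landweber exact, its formal group is that of $\G$, and $\pi_{2k}\Otop(U)=H^0(U,\omega^k)$. By definition, $\TAF=\Otop(\Xh)$.

\subsection{Results}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $n\geq 3$, and let $U\subseteq\Xh$ be any open substack which contains a point of height $n$, for example $U=\Xh$.
\begin{enumerate}
\item No complex orientation of $\Otop(U)$ satisfies the Ando criterion.
\item There is no $\Einf$-ring map $\MU\langle r\rangle\to\Otop(U)$ or $\MO\langle r\rangle\to\Otop(U)$, for any $r$.
\end{enumerate}
Both statements also hold for $\TAF$ when $n=2$ and $X$ is proper.
\end{thm}

The only Shimura stacks not covered are the non-proper curves. These are essentially modular curves \cite{BL2}, where the elliptic genera live.

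For affine $U$, the theorem gives even Landweber exact $\Einf$-rings of every height $n\geq 3$ with no $\Hinf$-complex orientation. Their $K(n)$-localizations do have such orientations, by \cite{Zhu}. So none of the orientations of Ando and Zhu spreads out from the formal neighborhood of a point to a Zariski neighborhood.

One might try to escape Theorem \ref{thm:main} by changing the bordism theory. Our second theorem limits how this can be done.

\begin{dfn}
Let $f\colon b\to\bgl_1(\Ss_{(p)})$ be a map of connective spectra, with Thom spectrum $Mf$. We say that $f$ \emph{detects the $e$-invariant} if, for some $k\geq 6$, the composite
\[\pi_{2k}b\xrightarrow{f}\pi_{2k-1}\Ss_{(p)}\xrightarrow{e}\Q/\Z_{(p)}\]
with the complex $e$-invariant is nonzero.
\end{dfn}

\begin{thm}\label{thm:general}
Suppose that $f$ detects the $e$-invariant and that $K(m)_*b=0$. Then there is no $\Einf$-ring map $Mf\to\Otop(U)$ in any of the following cases:
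\begin{enumerate}
\item[(a)] $U=\Xh$, the stack $X$ is proper, and $2\leq m\leq n$.
\item[(b)] $U=\Xh$ and $2\leq m<n$.
\item[(c)] $U$ is an open substack containing a point of height $n\geq 3$, and $m=2$.
\end{enumerate}
\end{thm}

\begin{exm}\label{exm:classical}
The spectrum $\tau_{\geq r}\ku$ is $K(2)$-acyclic. For even $k$, the complex $J$-homomorphism sends a generator of $\pi_{2k}\ku$ to a class with $e$-invariant $\pm B_k/k$, and this is not $p$-integral when $p-1$ divides $k$. There is also an $\Einf$-ring map $\MU\langle r\rangle\to\MO\langle r\rangle$. Therefore Theorem \ref{thm:general} implies Theorem \ref{thm:main}(2).
\end{exm}

\begin{exm}
Thom spectra over the spaces of $\BP$ and its truncations have been studied as higher analogues of $\mathrm{MString}$ \cite{HR,CHY}. Let $d$ be a positive multiple of $p-1$, let $s\geq 1$, and let $f$ be the composite
\[\Sigma^{2d}\BP\langle s\rangle\to\Sigma^{2d}\BP\langle 1\rangle\to\tau_{\geq 2}\ku_{(p)}\to\bgl_1(\Ss_{(p)}).\]
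By Theorem \ref{thm:general}, an $\Einf$-ring map $Mf\to\TAF$ requires $s\geq n-1$. If $X$ is proper, it requires $s\geq n$.
\end{exm}

\begin{rmk}
The acyclicity hypothesis cannot be dropped. If $X$ is a proper scheme, then $\omega$ is ample, so $\pi_*\TAF$ is even in large degrees by Serre vanishing. For $d\gg0$, every map $\Sigma^{2d}\MU\to\bgl_1(\TAF)$ is then null.
\end{rmk}

\begin{rmk}
The closest earlier result that we know of is due to Behrens--Hopkins \cite{BH}. Hovey \cite{Hov} showed that $\mathrm{EO}_{p-1}$ has no $\MO\langle r\rangle$-orientation for $p>3$, and they deduce the same for certain spectra $\TAF$ of height $p-1$. That obstruction applies even to homotopy ring maps. However, it comes from automorphisms of order $p$, so it disappears once the level is deep enough for $X$ to be a scheme. Our obstruction concerns only structured maps, but it is present at all primes and levels.
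\end{rmk}

Our starting point is an idea of Ando--Hopkins--Rezk \cite{AHR}: the characteristic series of an $\Einf$-orientation is annihilated by Rezk's logarithm \cite{Rez06}, which is a combination of Hecke operators. On the modular curve, the resulting relation is solved by Eisenstein series. In Section \ref{sec:LT}, we show that an orientation yields a solution which lifts a power of the Hasse invariant. In Section \ref{sec:global}, we rule out a global solution by an archimedean maximum principle, in the spirit of Hecke's bound for cusp forms. In Section \ref{sec:local}, we show that for $n\geq 3$ every Zariski local solution is global. This step begins with analytic continuation along a Hecke operator, as in \cite{Buz}. It ends with a proof that no divisor in the ordinary locus is stable under \'etale isogenies of $\G$.

\subsection{Further questions}

The following cases are not settled by our arguments.

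\begin{qst}
Does Theorem \ref{thm:main} hold for all \'etale neighborhoods of a point of height $n\geq 3$?
\end{qst}

\begin{qst}
Suppose that $X$ is not proper. Is there an $\Einf$-ring map $Mf\to\TAF$ for some $f$ which detects the $e$-invariant and has $K(n)$-acyclic source? At height $2$, the string orientation of $\tmf$ is of this kind.
\end{qst}

\section{Orientations of Lubin--Tate theories}\label{sec:LT}

This section contains the homotopy theory needed in the paper. From a structured orientation, we extract a single homotopy class which satisfies a Hecke relation and a congruence.

\begin{ntn}\label{ntn:LT}
Let $E$ be the Lubin--Tate theory of a formal group of height $n$ over a finite field, so that $\pi_{2k}E=\omega^k$. A \emph{point} of $E$ is a continuous ring map $a$ from $\pi_0E$ to the ring of integers of a finite extension of $\Q_p$ in $\Qb$. It determines a formal group $G_a$.

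If $H\subset G_a(\Zb)$ is a finite subgroup, then the isogeny $\phi_H\colon G_a\to G_a/H$ lifts a power of Frobenius. In this way $G_a/H$ defines a new point $a_H$. For $h\in\pi_{2k}E\otimes\Q$, we put
\[(\psi_Hh)(a)=\phi_H^*\big(h(a_H)\big).\]
\end{ntn}

\begin{dfn}
Let $2\leq m\leq n$. We say that $h$ \emph{satisfies $(R_m)$} if, for every point $a$ and every subgroup $W\subseteq G_a[p](\Zb)$ of rank $m$,
\begin{equation}\label{eq:R}
\sum_{i=0}^m(-1)^ip^{i(i-3)/2}\sum_{H\subseteq W,\ \rk H=i}(\psi_Hh)(a)=0.
\end{equation}
We say that $h$ is a \emph{Hasse lift} if $p-1$ divides $k$, the class $h$ lies in $\pi_{2k}E$, and $h\equiv c\,v_1^{k/(p-1)} \bmod p$ for some $c\in\F_p^\times$.
\end{dfn}

For $m=2$, the relation reads
\begin{equation}\label{eq:R2}
p\,h-\sum_{L}\psi_Lh+\psi_Wh=0,
\end{equation}
where $L$ runs over the $p+1$ lines in the plane $W$.

\begin{prop}\label{prop:top}
Let $R\to E$ be a map of $p$-local $\Einf$-rings, and let $2\leq m\leq n$. Assume one of the following:
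\begin{enumerate}
\item $m=2$, and $R$ has a complex orientation satisfying the Ando criterion.
\item There is an $\Einf$-ring map $Mf\to R$, where $f$ detects the $e$-invariant and $K(m)_*b=0$.
\end{enumerate}
Then, for some $k\geq 6$, the image of $\pi_{2k}R\otimes\Q\to\pi_{2k}E\otimes\Q$ contains a Hasse lift which satisfies $(R_m)$.
\end{prop}

In both cases the congruence will come from the next lemma.

\begin{lem}\label{lem:hasse}
Let $\xi\in\MU_{2k}\otimes\Q/\Z_{(p)}$ be a comodule primitive of order $p^s>1$. If $g\in\pi_{2k}E\otimes\Q$ represents the image of $\xi$ in $\pi_{2k}E\otimes\Q/\Z$, then $p^sg$ is a Hasse lift.
\end{lem}

\begin{proof}
The primitives of $\MU_*/p$ form the ring $\F_p[v_1]$ \cite{Land}. Hence $p^{s-1}\xi=c\,v_1^{k/(p-1)}/p$ for some $c\in\F_p^\times$.
\end{proof}

\subsection{The Ando criterion}

\begin{rec}[{\cite[\S5]{AHS}, \cite[\S4.4]{Sen}}]
A complex orientation of $E$ gives a coordinate $t_a$ on each $G_a$, well defined up to a scalar. If the orientation satisfies the Ando criterion, then for each subgroup $H$ of order $p$ there is a nonzero constant $c$ with
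\begin{equation}\label{eq:ando}
t_{a_H}(\phi_H(x))=c\prod_{Q\in H}t_a(x+Q).
\end{equation}
By composing isogenies, the same holds for every finite subgroup $H$.
\end{rec}

\begin{proof}[Proof of Proposition \ref{prop:top}(1)]
Let $t$ be the coordinate given by the orientation, let $w$ be its logarithm, and let $\partial=d/dw$ be the invariant derivation. Put
\[g_k=\big(\partial^k\log(t/w)\big)(0)\in\pi_{2k}R\otimes\Q.\]
The induced orientation of $E$ satisfies the Ando criterion. An isogeny pulls a logarithm back to a scalar multiple of a logarithm, so \eqref{eq:ando} gives
\[(\psi_Hg_k)(a)=g_k(a)+\sum_{0\neq Q\in H}(\partial^k\log t_a)(Q).\]
Each nonzero element of a plane lies on exactly one of its $p+1$ lines. Therefore $g_k$ satisfies \eqref{eq:R2}.

The class $g_k$ is the image of a universal class in $\MU_{2k}\otimes\Q$, one of Miller's divided Bernoulli numbers \cite{Mil}. Multiplying $t$ by a power series $\epsilon$ with constant term $1$ changes it by $(\partial^k\log\epsilon)(0)$, which is integral. So its class $\xi\in\MU_{2k}\otimes\Q/\Z_{(p)}$ is primitive. For $t=e^w-1$ and even $k$, we have $g_k=B_k/k$. By von Staudt's theorem, $\xi\neq0$ for every even $k\geq 6$ divisible by $p-1$. Now apply Lemma \ref{lem:hasse}.
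\end{proof}

\subsection{The logarithm}

\begin{rec}\label{rec:power}
Let $W=(\Z/p)^m$, with character group $W^\vee$, and let $E'$ be any Lubin--Tate theory of height at least $m$. Let $\mathcal{D}(E')$ be the ring obtained from $E'^0(BW^\vee)$ by inverting $p$ and the Euler classes of the nontrivial characters of $W^\vee$. It classifies injections of $W$ into the formal group. It is a domain, finite over $\pi_0E'[1/p]$ \cite[\S4]{Dri}.

For $H\subseteq W$, the power operation attached to the $W^\vee$-set $H^\vee$, evaluated on $S^{2k}$, gives a map
\[\psi_H\colon\pi_{2k}E'\to\mathcal{D}(E')\otimes_{\pi_0E'}\pi_{2k}E'.\]
These maps are natural for $\Einf$-ring maps, including those which change the height. For $E'=E$, they specialize to the operations of Notation \ref{ntn:LT} \cite{And,AHS}.
\end{rec}

\begin{rec}[{Rezk \cite[Theorem 1.11]{Rez06}}]\label{rec:log}
The Bousfield--Kuhn functor gives an equivalence $L_{K(m)}\gl_1(R)\simeq L_{K(m)}R$, natural in the $\Einf$-ring $R$. If $E'$ has height exactly $m$, the resulting map $\ell\colon\gl_1(E')\to E'$ is given on $\pi_{2k}$, for $k>0$, by
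\[\ell(g)=\sum_{i=0}^m(-1)^ip^{i(i-3)/2}\sum_{H\subseteq W,\ \rk H=i}\psi_Hg.\]
\end{rec}

To use this formula when $m<n$, we need to lower the height without losing information.

\begin{lem}\label{lem:lower}
For $2\leq m\leq n$, there is a Lubin--Tate theory $E'$ of height $m$ and an $\Einf$-ring map $E\to E'$ such that $\mathcal{D}(E)\to\mathcal{D}(E')$ is injective.
\end{lem}

\begin{proof}
The localization of $E$ at the prime ideal $I=(p,v_1,\dots,v_{m-1})$ is not $K(m)$-acyclic. Every nonzero $K(m)$-local $\Einf$-ring maps to a Lubin--Tate theory $E'$ of height $m$ \cite{BSY}. We thus obtain a map $E\to E'$ which induces a map $(\pi_0E)_I\to\pi_0E'$.

Both rings are regular local of dimension $m$, and $p,v_1,\dots,v_{m-1}$ is a regular system of parameters in each. The map is therefore injective on associated graded rings, and so it is injective. Finally, $\mathcal{D}(E)$ is a domain which is finite over $\pi_0E[1/p]$, so any nonzero ideal of $\mathcal{D}(E)$ has nonzero intersection with $\pi_0E[1/p]$.
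\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}(2)]
Write $\Ss$ for $\Ss_{(p)}$, and let $b'$ be the fiber of $f$. By \cite{ABGHR}, the orientation is a nullhomotopy of $b\to\bgl_1(R)$. Equivalently, it is a factorization
\[\gl_1(\Ss)\to b'\to\gl_1(R).\]
Choose $k\geq6$ and $\beta\in\pi_{2k}b$ with $e(f\beta)\neq0$. Choose $j$ with $p^jf\beta=0$, and a lift $\alpha\in\pi_{2k}b'$ of $p^j\beta$. Let $g\in\pi_{2k}\gl_1(R)=\pi_{2k}R$ be the image of $\alpha$.

We first show that the image of $g$ in $\pi_{2k}E$ satisfies $(R_m)$. Let $E\to E'$ be as in Lemma \ref{lem:lower}. Since $b$ is $K(m)$-acyclic, we have $L_{K(m)}b'\simeq L_{K(m)}\gl_1(\Ss)\simeq L_{K(m)}\Ss$. By naturality, $\ell(g)$ lies in the image of the unit map
\[\pi_{2k}L_{K(m)}\Ss\to\pi_{2k}E'.\]
This image is zero: it is fixed by the central subgroup $\Z_p^\times$ of the stabilizer group, which acts on the torsionfree group $\pi_{2k}E'$ through a character of infinite order. So the sum in Recollection \ref{rec:log} vanishes over $\mathcal{D}(E')$. By Lemma \ref{lem:lower} it vanishes over $\mathcal{D}(E)$, which gives $(R_m)$.

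We now find the congruence. Let $T=S^{2k-1}\cup_{p^j}e^{2k}$. The classes $\alpha$ and $\beta$ extend to a map of cofiber sequences
\[\big(\Sigma^\infty T\to S^{2k}\xrightarrow{p^j}S^{2k}\big)\longrightarrow\big(\gl_1(\Ss)\to b'\to b\big).\]
Its first component restricts to $\pm f\beta$ on the bottom cell. The composite of this component with $\gl_1(\Ss)\to\gl_1(R)$ is the pinch map followed by $g$. View it as a pointed map $T\to\mathrm{GL}_1(\Ss)$ and subtract $1$. This gives a class in $\pi_{2k}(\Ss;\Z/p^j)$ whose Bockstein is $\pm f\beta$ and whose Hurewicz image in $\pi_{2k}(R;\Z/p^j)$ is the reduction of $g$.

Let $\xi\in\MU_{2k}/p^j\subset\MU_{2k}\otimes\Q/\Z_{(p)}$ be the $\MU$-Hurewicz image of this class. It is primitive, and it is nonzero because its Todd genus is $\pm e(f\beta)$. Its image in $\pi_{2k}E\otimes\Q/\Z$ is represented by $g/p^j$. Lemma \ref{lem:hasse} completes the proof.
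\end{proof}

\section{Nonexistence of global orientations}\label{sec:global}

Here we prove Theorems \ref{thm:main} and \ref{thm:general} for $U=\Xh$. After collecting some facts about $X$, we spread the relation $(R_m)$ from a point of height $n$ over its connected component. We then compare the sizes of its terms over $\CC$.

\begin{cnv}
Orientations pull back along the finite \'etale covers obtained by shrinking $K^p$. We therefore assume from now on that $K^p$ is neat, so that $X$ is a quasi-projective scheme.
\end{cnv}

\subsection{The geometry of the Shimura variety}

\begin{rec}[{\cite[Chapters 7 and 14]{BL}, \cite{HT}}]\label{rec:ST}
Deforming a point of $X_0$ is equivalent to deforming $\G$. Consequently, the zero scheme of the Hasse invariant $\Ha=v_1\in H^0(X_0,\omega^{p-1})$ is a smooth divisor, whose generic points have height exactly $2$.

Points of height $n$ exist. The completed local ring of $X$ at such a point $y$ is $\pi_0E$, for a Lubin--Tate theory $E$ as in Notation \ref{ntn:LT}. If $U$ is an affine neighborhood of $y$, then $E$ is a factor of $L_{K(n)}\Otop(U)$ by \cite{GH}. Thus, for any open $U$ containing $y$, there is an $\Einf$-ring map $\Otop(U)\to E$ whose effect on $\pi_{2k}$ factors through $H^0(U,\omega^k)$.
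\end{rec}

\begin{ntn}
Fix such a point $y$. Let $Z\subseteq X_0$ and $\Zh\subseteq\Xh$ be the connected components containing it. Let $Z^{\ord}\subset Z$ and $\Zh^{\ord}\subset\Zh$ be the ordinary loci, and let $Z_2=Z\smallsetminus Z^{\ord}$.
\end{ntn}

Since $Z$ is smooth and irreducible, a section of $\omega^k$ on an open subset of $Z$ or $\Zh$ is determined by its restriction to any nonempty open subset. If it is defined at $y$, it is also determined by its expansion there.

\begin{rec}[{\cite[Theorems 6.4.1.1 and 7.2.4.1]{Lan}}]\label{rec:cpt}
We use two consequences of the theory of compactifications.
\begin{enumerate}
\item The variety $Z$ is open in a normal projective variety $Z^*$, on which $Z_2$ is the support of an ample effective divisor.

Indeed, take the normalized closure of $Z$ in the minimal compactification, and the divisor of the classical Hasse invariant of $A$. This divisor misses the boundary. For when $A$ degenerates, the toric part accounts for the one dimension of $\G$, and so the abelian part is ordinary.

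\item The scheme $X$ is the complement of a relative normal crossings divisor in a smooth proper compactification. Hence $Z$ is the entire special fiber of a connected component of $X$.

Moreover, if $X$ is not proper, then neither is its generic fiber, and the unitary group is isotropic over $\Q$. Since the signature is $(1,n-1)$, this forces $B\cong M_n(F)$.
\end{enumerate}
\end{rec}

\subsection{Isogenies}

\begin{cnstr}\label{cnstr:isog}
Let $A$ be a point of $X$ over some base, and let $H\subset\G$ be a finite flat subgroup of order $p^i$. It determines an $\mathcal{O}_B$-stable subgroup $H^n\subset A[u^i]$. Let $A_H$ be the quotient of $A$ by the sum of $H^n$ and its annihilator in $A[\bar u^i]$ under the Weil pairing. Let $\phi_H\colon A\to A_H$ be the quotient map.

Then $A_H$ has a prime-to-$p$ polarization $\lambda_H$ with
\begin{equation}\label{eq:pol}
\phi_H^*\lambda_H=p^i\lambda.
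\end{equation}
With the level structure transported along $\phi_H$, it is a point of $X$ whose $p$-divisible group is $\G/H$. The following properties are immediate from the construction.
\begin{enumerate}
\item If $H\subseteq H'$, then $(A_H)_{H'/H}=A_{H'}$.
\item In characteristic $p$, if $H$ is the kernel of the $i$th power of Frobenius on $\G$, then $A_H=A^{(p^i)}$ and $\phi_H$ is the relative Frobenius.
\item The map $\sigma(A)=A_{\G[p]}=A/A[u\bar u^{n-1}]$ is an automorphism of $X$ which preserves heights. Its inverse is given by tensoring with the ideal $u\bar u^{n-1}$.
\end{enumerate}
\end{cnstr}

For a section $h$ of $\omega^k$ defined at $A_H$, we put $(\psi_Hh)(A)=\phi_H^*(h(A_H))$. Over $\Zb$, we identify finite flat subgroups with their groups of points. By property (2), this notation agrees with Notation \ref{ntn:LT} on the $\Zb$-points which reduce to $y$. We say that a section defined near $y$ \emph{satisfies $(R_m)$} if its image in $\pi_{2k}E$ does.

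\begin{lem}\label{lem:section}
Let $U\subseteq\Zh$ be an open neighborhood of $y$, and suppose that $R=\Otop(U)$ satisfies one of the hypotheses of Proposition \ref{prop:top}. Then there are $k\geq6$ and $h\in H^0(U,\omega^k)$ such that $h$ satisfies $(R_m)$ and
\[h\equiv c\,\Ha^{k/(p-1)}\bmod p,\qquad c\in\F_p^\times.\]
\end{lem}

\begin{proof}
Proposition \ref{prop:top} gives $h\in H^0(U,\omega^k)[1/p]$ whose image in $\pi_{2k}E\otimes\Q$ is a Hasse lift satisfying $(R_m)$. The map $H^0(U,\omega^k)/p\to\pi_{2k}E/p$ is injective. So $h$ is integral, and the congruence may be checked at $y$.
\end{proof}

\begin{lem}\label{lem:spread}
\begin{enumerate}
\item Let $A\in X(\Zb)$ and $H\subseteq\G[p]$. Then $A$ lies in $\Zh$ if and only if $A_H$ does.
\item Let $U\subseteq\Zh$ be an open neighborhood of $y$, and suppose that $h\in H^0(U,\omega^k)$ satisfies $(R_m)$. Then $y$ has an open neighborhood $U_1\subseteq U$ such that, for every $A\in U_1(\Zb)$, all the points $A_H$ with $H\subseteq\G[p]$ lie in $U$, and \eqref{eq:R} holds at $A$ for every $W\subseteq\G[p]$ of rank $m$. If $U=\Zh$, we may take $U_1=\Zh$.
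\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi\colon Y\to X$ be the normalization of $X$ in the finite \'etale cover of $X[1/p]$ which parametrizes isomorphisms $\F_p^n\cong\G[p]$. It is a finite map.

The scheme of subgroups of $\G[p]$ of a given order is proper over $X$. It is quasi-finite because $\G$ is one-dimensional, and so it is finite. As $Y$ is normal, each subspace $H\subseteq\F_p^n$ therefore extends to a finite flat subgroup over $Y$. This gives maps $\pi_H\colon Y\to X$ classifying $A_H$. Over $y$, every subgroup is the kernel of a power of Frobenius. So $\pi_H$ sends all of $\pi^{-1}(y)$ to the closed point $y$.

Every irreducible component of $\pi^{-1}(Z)$ has dimension $n-1$. It therefore maps onto $Z$ and meets $\pi^{-1}(y)$. It follows that $\pi_H(\pi^{-1}Z)\subseteq Z$, which is one implication in (1). In particular $\sigma(Z)=Z$. The converse now follows from $\sigma(A)=(A_H)_{\G[p]/H}$.

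For (2), let $U_1$ be the complement in $\Zh$ of the closed set $\bigcup_H\pi(\pi_H^{-1}(Z\smallsetminus U))$. It contains $y$. Fix $W\subseteq\F_p^n$ of rank $m$. After multiplication by $p$, the left side of \eqref{eq:R} defines a section $\delta$ of the completion of $\pi_*\mathcal{O}_Y\otimes\omega^k$ over $U_1$.

The completed stalk of $\pi_*\mathcal{O}_Y$ at $y$ is $p$-torsionfree, and becomes finite \'etale over $\pi_0E[1/p]$ when $p$ is inverted. Its elements are thus determined by their values at $\Zb$-points. By $(R_m)$, the expansion of $\delta$ at $y$ is zero. The torsionfree sheaf $\pi_*\mathcal{O}_Y$ embeds locally in a free sheaf, and $U_1$ is irreducible. Hence $\delta=0$.
\end{proof}

\subsection{The maximum principle}

\begin{prop}\label{prop:vanish}
Let $k\geq6$, and suppose that $h\in H^0(\Zh,\omega^k)$ satisfies $(R_m)$. Assume that $X$ is proper or that $m<n$. Then $h$ vanishes at some $\Zb$-point of $\Zh^{\ord}$.
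\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general} for $U=\Xh$, assuming Proposition \ref{prop:vanish}]
Suppose that one of the orientations in question exists. In the case of Theorem \ref{thm:main}, put $m=2$ and use Example \ref{exm:classical} for part (2). In every case, $X$ is proper or $m<n$. Lemma \ref{lem:section} gives a section $h$ on $\Zh$ which satisfies $(R_m)$ and is congruent to a unit times a power of $\Ha$. Such a section generates $\omega^k$ on $\Zh^{\ord}$. This contradicts Proposition \ref{prop:vanish}.
\end{proof}

To prove the proposition, we fix a field isomorphism $\Qb\cong\CC$ and use the Petersson norm.

\begin{cnstr}
The polarization of a point of $X$ is defined up to a positive element of $\Z_{(p)}^\times$. We normalize it by requiring that the level structure respect the pairings up to an element of $\prod_{l\neq p}\Z_l^\times$. Since $p$ lies in this group, $\lambda_H$ is normalized whenever $\lambda$ is.

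At a complex point, the Riemann form of $\lambda$ is a hermitian metric on $\mathrm{Lie}(A)$. Restricting it to the line dual to $\omega$ gives a continuous metric on $\omega^k$ over $X(\CC)$. By \eqref{eq:pol}, the derivative of $\phi_H$ multiplies lengths by $|H|^{1/2}$. Therefore
\begin{equation}\label{eq:norm}
\|(\psi_Hh)(A)\|=|H|^{k/2}\,\|h(A_H)\|.
\end{equation}
\end{cnstr}

We need a set of points which is closed under enough isogenies and on which $\|h\|$ has a maximum.

\begin{lem}\label{lem:sigma}
In the situation of Proposition \ref{prop:vanish}, there is a subset $\Sigma\subseteq\Zh(\Zb)$, together with a subgroup $M_A\subseteq\G[p]$ for each $A\in\Sigma$, such that:
\begin{enumerate}
\item $\Sigma$ contains a point with ordinary reduction, and $\|h\|$ attains a maximum on $\Sigma$.
\item If $A\in\Sigma$ and $H\subseteq M_A$, then $A_H\in\Sigma$.
\item Every point of $\Sigma$ has the form $A_W$, with $A\in\Sigma$ and $W\subseteq M_A$ of rank $m$.
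\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $X$ is proper. Take $\Sigma=\Zh(\Zb)$ and $M_A=\G[p]$. Then $\Sigma$ is the set of complex points of a connected component of $X$, which is compact. By formal GAGA, $h$ is an algebraic section on this component, so $\|h\|$ is continuous. This gives (1), and (2) follows from Lemma \ref{lem:spread}(1). For (3), let $A'\in\Sigma$ and choose a subgroup $H\subseteq\G[p]$ of rank $n-m$ at $\sigma^{-1}A'$. Then $A=(\sigma^{-1}A')_H$ and $W=\G[p]/H$ satisfy $A_W=A'$.

Now suppose that $X$ is not proper, so that $m<n$ and $B\cong M_n(F)$. We will find a finite set $\Sigma$. Choose a complex point on the component of $X$ which contains $Z$. By Morita equivalence and complex uniformization \cite[\S8]{Kot}, it is described by the following data:
\begin{itemize}
\item a hermitian $F$-vector space $V$ of signature $(1,n-1)$, with a prime-to-$p$ level structure;
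\item a lattice $\Lambda\subset V\otimes_FF_u$, the Tate module of $\G$, which determines the lattice at $\bar u$ by duality;
\item a positive line in $V\otimes_\Q\mathbb{R}$.
\end{itemize}
Varying the positive line does not change the component. By weak approximation, we may take it to be spanned by a vector $v\in V$ such that $\Lambda$ is the direct sum of its intersections with the $u$-completions of $Fv$ and $v^\perp$. Call a lattice with this property \emph{split}.

Keep the line and the level structure fixed. Consider all points obtained by replacing $\Lambda$ with another split lattice and scaling the hermitian form by a power of $p$. Let $G'$ be the group of similitudes of $V$ which preserve $Fv$. The choices just described form a single orbit under
\[G'(\Q_p)\cong \mathrm{GL}_1(\Q_p)\times \mathrm{GL}_{n-1}(\Q_p)\times\Q_p^\times.\]
They give only finitely many points of $X(\CC)$, by the finiteness of class numbers for $G'$ \cite{Bor}.

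The abelian variety at each of these points is isogenous to a product of elliptic curves with complex multiplication by $F$. It has potentially good reduction, which is ordinary because $p$ splits in $F$. So these points lie in $X(\Zb)$. Let $\Sigma$ consist of those which lie in $\Zh$. It is nonempty by Recollection \ref{rec:cpt}(2), and it is finite, so (1) holds.

Let $M_A\subset\G[p]=p^{-1}\Lambda/\Lambda$ be the summand of rank $n-1$ coming from $v^\perp$. Passing from $A$ to $A_H$ replaces $\Lambda$ by the preimage of $H$ and multiplies the form by $|H|$. For $H\subseteq M_A$, the new lattice is split. Conversely, since $m\leq n-1$, we may shrink the $v^\perp$-summand of any split lattice to a sublattice with quotient $(\Z/p)^m$, and divide the form by $p^m$. Together with Lemma \ref{lem:spread}(1), this proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
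Let $\mu$ be the maximum of $\|h\|$ on $\Sigma$. Write a point where it is attained as $A_W$, as in Lemma \ref{lem:sigma}(3). By Lemma \ref{lem:spread}(2), the relation \eqref{eq:R} holds for $A$ and $W$.

Put $q=p^{k/2-1}$, so that $q\geq4$. By \eqref{eq:norm}, the $i$th term of \eqref{eq:R} has norm at most $c_i\mu$, where
\[c_i=\binom{m}{i}_{p}\,p^{i(i-1)/2}q^i\]
and $\binom{m}{i}_p$ is the number of subgroups of rank $i$ in $W$. The term with $i=m$ has norm exactly $c_m\mu$. Hence $c_m\mu\leq\sum_{i<m}c_i\mu$.

On the other hand, the Gaussian binomial theorem gives $\sum_{i}c_i=\prod_{j=0}^{m-1}(1+p^jq)$. Thus
\[\frac{1}{c_m}\sum_{i=0}^mc_i=\prod_{j=0}^{m-1}\Big(1+\frac{1}{p^jq}\Big)<e^{2/q}<2.\]
So $\sum_{i<m}c_i<c_m$, which forces $\mu=0$. Therefore $h$ vanishes on all of $\Sigma$.
\end{proof}

\section{Nonexistence of local orientations}\label{sec:local}

\begin{cnv}
From here on, $n\geq3$.
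\end{cnv}

The remaining cases of our theorems follow from an extension result.

\begin{prop}\label{prop:extend}
Let $U\subseteq\Zh$ be an open neighborhood of $y$, and let $k\geq2$. Then every $h\in H^0(U,\omega^k)$ which satisfies $(R_2)$ extends to $\Zh$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}, assuming Proposition \ref{prop:extend}]
Only Theorem \ref{thm:main} for $n\geq3$ and Theorem \ref{thm:general}(c) remain. Choose $y$ in $U$, and replace $U$ by $U\cap\Zh$. Given an orientation, Lemma \ref{lem:section} yields a section $h$ on $U$ which satisfies $(R_2)$. By Proposition \ref{prop:extend}, it extends to $\Zh$. The congruence $h\equiv c\,\Ha^{k/(p-1)}$ holds on a dense open subset of $Z$, and hence on all of $Z$. So $h$ generates $\omega^k$ on $\Zh^{\ord}$. As $2<n$, this contradicts Proposition \ref{prop:vanish}.
\end{proof}

We first note two consequences of Recollection \ref{rec:cpt}(1). An ample divisor on a normal projective variety of dimension at least $2$ is connected \cite[Corollary III.7.9]{Har}. Since $Z_2$ is smooth, it is therefore irreducible. Also, every closed subvariety of $Z$ of positive dimension meets $Z_2$, because its closure in $Z^*$ does.

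We will reduce Proposition \ref{prop:extend} to the following lemma about the special fiber. Any pair $(A,H)$ over $\Fb$ with $H\subseteq\G[p]$ \'etale lifts to $\Zb$, so Lemma \ref{lem:spread}(1) shows that $A_H$ lies on $Z$ when $A$ does.

\begin{lem}\label{lem:stable}
Let $S\subsetneq Z^{\ord}$ be a closed subset. Suppose that $A_H\in S$ for every $A\in S(\Fb)$ and every \'etale subgroup $H\subseteq\G[p]$. Then $S$ has codimension at least $2$.
\end{lem}

\subsection{Continuation over the ordinary locus}

\begin{proof}[Proof of Proposition \ref{prop:extend}, assuming Lemma \ref{lem:stable}]
Over $\Zh^{\ord}$, let $C\subset\G[p]$ be the connected part, which is of multiplicative type and has order $p$. The map $A\mapsto A_C$ lifts the absolute Frobenius, so it preserves every open subset. Moreover, $\phi_C^*$ acts on $\omega$ as $p$ times an isomorphism. Hence $p^{-1}\psi_C$ is an endomorphism of the sheaf $\omega^k$ on $\Zh^{\ord}$, and it is divisible by $p^{k-1}$. Since $k\geq2$, the operator $1-p^{-1}\psi_C$ is an automorphism of this sheaf. Put
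\[h^*=h-p^{-1}\psi_Ch.\]
Let $\Omega\subseteq\Zh^{\ord}$ be the largest open subset to which $h^*$ extends. Then $h$ extends to $\Omega$ as well.

Let $U_1$ be as in Lemma \ref{lem:spread}(2). Let $A$ be a $\Zb$-point of $U_1\cap\Zh^{\ord}$, and let $W$ be a plane containing $C$. For each of the $p$ lines $L\neq C$ in $W$, the group $W/L$ is the connected part of $(\G/L)[p]$. So $\psi_L\psi_C=\psi_W$, and \eqref{eq:R2} becomes
\begin{equation}\label{eq:U}
h^*(A)=\frac1p\sum_{L\subset W,\ L\neq C}(\psi_Lh^*)(A).
\end{equation}

We now read \eqref{eq:U} in families. Let $\rho\colon P\to\Zh^{\ord}$ be the finite \'etale cover which parametrizes lines in $\G[p]/C$, or equivalently planes $W$ containing $C$. Let $\widetilde P\to P$ parametrize complements $L$ to $C$ in $W$. This is a torsor under $\mathrm{Hom}(W/C,C)$, so \'etale locally it is obtained by adjoining a $p$th root of a unit. In particular, it is finite flat and a homeomorphism, and its trace map is divisible by $p$.

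The condition $A_L\in\Omega$ defines an open subset of $\widetilde P$, and hence an open subset $P'\subseteq P$. On $P'$ we have the section
\[h'=p^{-1}\,\mathrm{Tr}_{\widetilde P/P}(\psi_Lh^*).\]
By \eqref{eq:U}, it agrees with $\rho^*h^*$ over $U_1\cap\Zh^{\ord}$. The two pullbacks of $h'$ to $P'\times_{\Zh}P'$ therefore agree on a dense open subset, and hence everywhere. By \'etale descent, $h^*$ extends to $\rho(P')$. That is, $\rho(P')\subseteq\Omega$.

Let $S=Z^{\ord}\smallsetminus\Omega$. We have just shown that if $A\in S(\Fb)$, then $A_L\in S$ for \emph{every} \'etale subgroup $L$ of order $p$. By iteration, $S$ satisfies the hypothesis of Lemma \ref{lem:stable}, so it has codimension at least $2$.

The irreducible divisor $Z_2$ meets $U$, since it contains $y$. Hence $h$ is defined on $U\cup\Omega$, whose complement in $Z$ has codimension at least $2$. Each reduction of $\Zh$ modulo $p^j$ is smooth over $\Z/p^j$, and so is Cohen--Macaulay. Therefore $h$ extends uniquely modulo each $p^j$, and thus extends to $\Zh$.
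\end{proof}

\subsection{Proof of Lemma \ref{lem:stable}}

We use a single correspondence, given by \'etale subgroups of rank $n-2$. It increases the multiplicity of an ordinary divisor by a factor of at most $p$. Along $Z_2$, however, it is the square of Frobenius, which increases multiplicities by a factor of $p^2$.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Let $D$ be the closure in $Z$ of the union of the codimension one components of $S$, regarded as a reduced divisor. Suppose that $D\neq0$. Then $D$ meets $Z_2$ but does not contain it. So $D_2=D|_{Z_2}$ is a nonzero effective divisor on the smooth variety $Z_2$.

Let $\Sub\to Z$ be the finite scheme of subgroups $H\subset\G[p]$ of order $p^{n-2}$, and let $\Sub^{\et}$ be the open subscheme where $H$ is \'etale. The scheme of bases of $H$ is an \'etale cover of $\Sub^{\et}$ and is open in $\G[p]^{n-2}$. So $\Sub^{\et}$ is flat over $Z$. Let $\Gamma$ be the normalization of the reduced closure of $\Sub^{\et}$ in $\Sub$, and define
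\[s,t\colon\Gamma\to Z,\qquad s(A,H)=A,\quad t(A,H)=A_H.\]
The map $s$ is finite, and each component of $\Gamma$ maps onto $Z$. The map $t$ is quasi-finite, since $\sigma(A)=(A_H)_{\G[p]/H}$ leaves only finitely many possibilities for $A$ once $A_H$ is known. Thus $s^*D$ and $t^*D$ are effective Cartier divisors on $\Gamma$. We claim that
\begin{equation}\label{eq:ineq}
s^*D\leq p\cdot t^*D.
\end{equation}

As $\Gamma$ is normal, it suffices to compare multiplicities along each component $\Delta$ of $s^{-1}(D)$. The generic point of $\Delta$ lies over a generic point of $D$, which is ordinary. Over $Z^{\ord}$, the scheme $\Sub^{\et}$ is a torsor, under a form of $\mu_p^{n-2}$, over the finite \'etale scheme of rank $n-2$ subgroups of $\G[p]/C$. This has two consequences.

First, $\Sub^{\et}$ is closed in $\Sub$ over $Z^{\ord}$, so $H$ is \'etale on a dense open subset of $\Delta$. By hypothesis, $t$ maps this subset into $S$. Since $t$ is quasi-finite, it follows that $t(\Delta)\subseteq D$. So $t^*D$ has multiplicity at least $1$ along $\Delta$.

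Second, the extension of function fields defined by $s$ is an extension unramified along $D$, followed by a purely inseparable extension of exponent at most $1$. So $s^*D$ has multiplicity at most $p$ along $\Delta$. This proves \eqref{eq:ineq}.

At a geometric generic point of $Z_2$, the group $\G[p]$ is the sum of its connected part, of order $p^2$, and an \'etale subgroup $H$ of order $p^{n-2}$. Lift this point of $\Sub^{\et}$ to $\Gamma$, and let $\Gamma_2$ be its reduced closure. At this point, $\G[p]/H$ is a connected subgroup of order $p^2$ in $\G/H$, so it is the kernel of the square of Frobenius. Construction \ref{cnstr:isog} now gives
\[\sigma\circ s=\Fr^2\circ t\qquad\text{on }\Gamma_2,\]
where $\Fr$ is the absolute Frobenius of $Z$. In particular, both $s$ and $t$ restrict to finite surjections $\Gamma_2\to Z_2$.

Therefore $\Gamma_2$ is not contained in the support of either side of \eqref{eq:ineq}, and we may restrict that inequality to $\Gamma_2$. Pullback along $\Fr^2$ multiplies Cartier divisors by $p^2$, so we obtain
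\[t^*\big(p^2\cdot\sigma(D_2)\big)\leq t^*\big(p\cdot D_2\big)\qquad\text{on }\Gamma_2.\]
Since $t\colon\Gamma_2\to Z_2$ is finite and surjective and $Z_2$ is normal, it follows that
\[p\cdot\sigma(D_2)\leq D_2.\]
But $\sigma$ is an automorphism of $Z_2$, so the largest multiplicity of a component of $\sigma(D_2)$ equals that of $D_2$. This number is positive, and we have reached a contradiction.
\end{proof}

\end{document}
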